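\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Con}{\operatorname{Con}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\bdy}{\partial}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\tZ}{\widetilde{Z}}

\begin{document}

\title{Fuchsian buildings of countably infinite thickness are all quasi-isometric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Up to quasi-isometry there is only one separable, visual hyperbolic space
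of asymptotic dimension two whose geodesics have short detours avoiding
any given compact set. Hence all Fuchsian buildings of countably infinite
thickness are quasi-isometric to one another, and to the Weil--Petersson
metric in complexity two. At infinity this is a quasisymmetric
uniformization theorem for the N\"obeling curve.
\end{abstract}

\maketitle

\section{Introduction}

Buildings are a standard source of quasi-isometric rigidity. A thick
irreducible Euclidean building of higher rank can be recovered from its
coarse geometry, whether or not it is locally finite~\cite{KL,KW}.
Bourdon and Pajot~\cite{BP} and Xie~\cite{Xie} proved the corresponding
theorem for locally finite Fuchsian buildings with cocompact lattices.
Their proofs rest on analysis on an Ahlfors regular boundary. They do not
apply to buildings of infinite thickness, such as those of Kac--Moody
groups over $\mathbb{Q}$. To our knowledge the quasi-isometric
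classification of these has remained open.

Our starting point is the work of Rafi and Schleimer~\cite{RS} on the
curve complex, another locally infinite hyperbolic space. They measure the
length of a detour around a ball centered on a geodesic. Connectivity of
the boundary supplies a detour. Finiteness modulo the mapping class group
bounds its length, provided the geodesic is cobounded. Other geodesics
have no such bound, and this contrast makes the curve complex rigid.

We treat the opposite situation, where every geodesic has short detours
and these can be moved off any compact set. We then say that the space has
\emph{generic detours} (Definition~\ref{Def:Detours}). The main result is:

\begin{theorem}\label{Thm:Main}
Any two separable, visual, geodesic hyperbolic spaces with asymptotic
dimension at most two and with generic detours are quasi-isometric.
\end{theorem}

\begin{corollary}\label{Cor:Buildings}
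Any two Fuchsian buildings in which every edge lies in countably
infinitely many chambers are quasi-isometric.
\end{corollary}

\begin{proof}
Such a building is separable and complete CAT$(-1)$. It is visual because
any two points lie in an apartment. Its asymptotic dimension is that of an
apartment~\cite{DS}, namely two. It has generic detours by
Proposition~\ref{Prop:Building}.
\end{proof}

So neither the shape of a chamber nor the links of the vertices survive a
quasi-isometry.

Here is a second application. For surfaces of complexity one the pants
graph is quasi-isometric to the tree of countably infinite
valence~\cite{BF}. The only other hyperbolic pants graphs are those of
complexity two~\cite{BrockFarb}. Aramayona, Parlier and Webb~\cite{APW}
showed that these are not quasi-isometric to any curve complex; for higher
complexity see Bowditch~\cite{Bowditch}. We identify their quasi-isometry
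type.

\begin{corollary}\label{Cor:Pants}
Let $S$ be the five-punctured sphere or the twice-punctured torus. Then
the pants graph of $S$, and the Teichm\"uller space of $S$ with the
Weil--Petersson metric, are quasi-isometric to each building of
Corollary~\ref{Cor:Buildings}.
\end{corollary}

\begin{proof}
The two models are quasi-isometric by Brock's theorem~\cite{Brock}. The
hyperelliptic quotient gives a bijection between the pants decompositions
of the two surfaces~\cite{Luo}. It is equivariant for a group with
finitely many orbits of edges in each graph, so it is a quasi-isometry.
Thus we may take the sphere. Its pants graph is visual, since translates
of one bi-infinite quasi-geodesic pass near every vertex. The other
hypotheses are Propositions~\ref{Prop:Pants} and~\ref{Prop:Asdim}.
\end{proof}

The hypothesis on detours cannot be weakened much. Locally finite Fuchsian
buildings have short detours, but not generic ones. The curve complex of
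the five-punctured sphere has asymptotic dimension two~\cite{BB}, and its
boundary is a linearly connected N\"obeling curve~\cite{HP,Wright}. Yet by
\cite{APW} it is not quasi-isometric to the spaces above.

\subsection*{Outline of the paper}
Section~\ref{Sec:Detours} constructs generic detours. For the pants graph
we combine Gabai's theorem with finiteness modulo the mapping class group,
as Rafi and Schleimer do, and then twist the detours.
Section~\ref{Sec:Boundary} shows that the boundary of a space as in
Theorem~\ref{Thm:Main} is a \emph{uniform N\"obeling curve}
(Definition~\ref{Def:Curve}). It remains to prove:

\begin{theorem}\label{Thm:Unique}
Any two uniform N\"obeling curves of diameter one have quasi-isometric
hyperbolic cones. If both are complete then they are quasisymmetrically
homeomorphic.
\end{theorem}

This is a metric counterpart of the topological characterization of the
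N\"obeling curve by Kawamura, Levin and Tymchatyn~\cite{KLT}. It settles a
case of the quasisymmetric uniformization problem~\cite{Bonk}, alongside
those of the circle~\cite{TV} and the Cantor set~\cite{DaSe}. For
comparison, the Menger curve carries uncountably many quasisymmetry
classes~\cite{Hakobyan}.

The proof goes back and forth between graphs approximating the two spaces,
in the manner of~\cite{Bestvina,KLT}. The difficulty is that the
distortion of the matching tends to grow at each step. In
Sections~\ref{Sec:Wires} and~\ref{Sec:Lifting} we show that, if the scale
may vary from point to point, a step can replace distortion $A$ by
$O(\log A)$. Section~\ref{Sec:Unique} finishes the argument. We do not
treat boundaries of higher dimension.

\section{Background}

\subsection*{Hyperbolic spaces}
Let $X$ be a geodesic hyperbolic space with base point $o$. \emph{Rays}
and \emph{lines} are geodesic up to a fixed additive error. The space is
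\emph{visual} if every point is uniformly close to a ray from $o$. For any
$P \in X$ the Gromov products satisfy, up to a bounded error,
\begin{equation}\label{Eqn:Base}
(\xi|\eta)_o = d(o,P) + (\xi|\eta)_P - (\xi|o)_P - (\eta|o)_P .
\end{equation}
We give $\bdy X$ a visual metric of diameter one, comparable to
$e^{-\nu(\xi|\eta)_o}$.

The \emph{cone} over a space $Z$ of diameter one is
$\Con(Z) = Z \times (0,1]$, with distance
$2\log\big((d(z,z') + \max\{h,h'\})/\sqrt{hh'}\big)$ between $(z,h)$ and
$(z',h')$.

\begin{theorem}[Bonk--Schramm~\cite{BS}]\label{Thm:BS}
Cones are hyperbolic and roughly geodesic. The boundary $\bdy X$ is
complete, and if $X$ is visual then $X$ is quasi-isometric to
$\Con(\bdy X)$. A quasi-isometry between cones over complete spaces
induces a quasisymmetric homeomorphism between those spaces. \qed
\end{theorem}

We say $X$ has \emph{asymptotic dimension at most two} if, for every $D$,
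it has a partition into uniformly bounded sets of three colors, with
distinct sets of one color more than $D$ apart.

\subsection*{Detours}
Let $N$ be a function. A path in $\bdy X$ is \emph{$N$--short at}
$P \in X$ if, for every $R$, it can be cut into at most $N(R)$ subpaths,
on each of which all Gromov products based at $P$ are at least $R$.

\begin{definition}\label{Def:Detours}
The space $X$ has \emph{generic detours} if $\bdy X$ has more than one
point and there are $c$ and $N$ with the following property. Let
$x \neq y$ lie in $\bdy X$ and let $E \subset \bdy X$ be compact. Then
there are a $c$--quasi-geodesic $(P_i)_{i \in \ZZ}$ from $x$ to $y$ and
paths $c_i$ in $\bdy X$, each starting where the previous one ends, such
that
\begin{itemize}
\item $c_i$ is $N$--short at $P_i$, and
\item $(\xi|e)_{P_i} \leq c$ for all $\xi \in c_i$ and
$e \in E \cup \{o\}$.
\end{itemize}
\end{definition}

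\subsection*{Uniform N\"obeling curves}
Fix $\theta \in (0,1]$. The \emph{size} $|\gamma|$ of a path is the
infimum of the $\ell$ for which $\gamma$ can be parametrized by $[0,1]$
with $d(\gamma(s),\gamma(t)) \leq \ell|s-t|^\theta$. Size bounds diameter.
By H\"older's inequality it is subadditive under finite or infinite
concatenation. A path of size $Lr$ can be cut into subpaths of size at
most $r$, whose number is bounded in terms of $L$ and $\theta$. We write
$N_r(\cdot)$ for the $r$--neighborhood.

\begin{definition}\label{Def:Curve}
A separable metric space $Z$ of diameter at least $1/C$, where $C \geq 1$,
is a \emph{$(C,\theta)$--curve} if the following hold.
\begin{itemize}
\item[(P)] Any $x$ and $y$ are connected by a path of size at most
$C\,d(x,y)$.
\item[(A)] If $d(x,y) \leq 1/C$ and $E$ is compact, this path can be
chosen so that $d(z,E) \geq \min\{d(z,x),d(z,y)\}/C$ for all $z$ on it.
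\item[(D)] For every $r \leq 1/C$ there is a partition of $Z$ into pieces
of diameter at most $Cr$, such that any set of diameter at most $r$ meets
at most two pieces.
\end{itemize}
A \emph{uniform N\"obeling curve} is a $(C,\theta)$--curve for some $C$
and $\theta$.
\end{definition}

We may always increase $C$ or decrease $\theta$. To \emph{join} two points
means to take a path given by (P).

\section{Detours are generic}\label{Sec:Detours}

\subsection*{Buildings}
The apartments of a Fuchsian building are hyperbolic planes, tiled by the
reflection group of a compact polygon. We use the complete system of
apartments, and two standard facts. Every geodesic line lies in an
apartment~\cite{CH}. The union of a half-apartment and a chamber having an
edge on its wall lies in an apartment~\cite[Chapter~5]{AB}.

\begin{proposition}\label{Prop:Building}
A Fuchsian building in which every edge lies in infinitely many chambers
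has generic detours.
\end{proposition}

\begin{proof}
Let $\ell$ be the geodesic from $x$ to $y$, and let $A$ be an apartment
containing it. Let $\Omega$ be the intersection of the half-apartments of
$A$ that contain the $1$--neighborhood of $\ell$ in $A$. By cocompactness,
every sufficiently long segment in $A$ crosses a wall at a definite angle.
So any point far from $\ell$ is separated from this neighborhood by a
wall. Thus $\Omega$ is a convex union of chambers in a bounded
neighborhood of $\ell$. Its angles are bounded below. Its sides have
bounded length, since their distance from $\ell$ is bounded above and
below.

Let $m_1, m_2, \dots$ be the walls containing the sides. Let $p_j$ be the
midpoint of an edge $\sigma_j \subset m_j \cap \Omega$. Put
$P_i = \ell(i)$. Fix one of the two arcs of $\bdy A$ from $x$ to $y$, and
let $c_i$ be the part that projects into $\ell([i,i+1])$. Given
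$\xi \in c_i$, consider the ray to $\xi$ from its projection to $\Omega$.
This ray leaves some side at a definite angle. So there is a constant
$\varepsilon > 0$ and, for each $\xi$, an index $j$ with $p_j$ boundedly
close to $P_i$, such that $[p_j,\xi)$ lies on the far side of $m_j$ and
makes an angle at least $\varepsilon$ with $m_j$.

The space of directions at $p_j$ consists of two poles joined by one arc
for each chamber containing $\sigma_j$. The directions toward
$E \cup \{o\}$ form a compact set. So we may pick a chamber
$C_j \not\subset \Omega$ containing $\sigma_j$, whose arc contains none of
these directions at distance $\varepsilon/2$ or more from the poles.

Now bend $A$ along $m_1, m_2, \dots$ in turn. At step $j$ keep the
half-apartment bounded by $m_j$ that contains $\Omega$, and complete it to
an apartment containing $C_j$. The chambers $C_k$ with $k<j$ are kept,
because only $m_k$ separates $C_k$ from $\Omega$. Each chamber is
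separated from $\Omega$ by finitely many walls. So the process converges
to an apartment $A'$ containing $\Omega$ and all the $C_j$.

Transfer the $c_i$ to $\bdy A'$. They are uniformly short, as $A'$ is an
isometrically embedded hyperbolic plane. At $p_j$ the direction toward
$\xi$ makes an angle at least $\varepsilon/2$ with the direction toward
any $e \in E \cup \{o\}$. The CAT$(-1)$ inequality bounds $(\xi|e)_{p_j}$,
and hence $(\xi|e)_{P_i}$.
\end{proof}

\subsection*{The pants graph}
Let $X$ be the pants graph of the five-punctured sphere and $G$ the pure
mapping class group. A curve $\alpha$ bounds a four-holed sphere
$Y_\alpha$. The vertices containing $\alpha$ span a Farey graph
$F_\alpha$, fixed pointwise by the Dehn twist $T_\alpha$. We use the
subsurface projections of Masur and Minsky~\cite{MM}. Projection to
$Y_\alpha$ is a coarsely Lipschitz retraction of $X$ onto $F_\alpha$. It
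is bounded on $F_\beta$ when $\beta$ is disjoint from $\alpha$. So
$F_\alpha$ is quasi-convex, and has a closed limit set
$\Lambda_\alpha \subset \bdy X$.

For a vertex $P = \{\alpha,\beta\}$ put
$\depth_P(\xi,\alpha) = \sup_{Q \in F_\alpha}(\xi|Q)_P$. This is bounded
on compact sets that miss $\Lambda_\alpha$. The smaller of
$\depth_P(\xi,\alpha)$ and $\depth_P(\xi,\beta)$ is uniformly bounded. In
particular $\Lambda_\alpha$ and $\Lambda_\beta$ are disjoint.

\begin{lemma}[Twisting]\label{Lem:Twist}
For every $b$ there is a constant $c$ as follows. Let
$P = \{\alpha,\beta\}$. Let $K, E \subset \bdy X$ have compact closures,
with $\depth_P(\cdot,\alpha) \leq b$ on $K$. Then for all sufficiently
large $n$ and all $m$,
\[
(T_\alpha^n T_\beta^m \xi \,|\, e)_P \leq c
\qquad\text{for all } \xi \in K,\ e \in E \cup \{o\}.
\]
\end{lemma}

\begin{proof}
Let $\delta$ be much larger than the hyperbolicity constant. Choose
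$t = t(b)$ so that rays from $P$ to $K$ are more than $10\delta$ from
$F_\alpha$ at time $t$. By compactness their positions at time $t$ lie
within $\delta$ of a finite set $U$, which we may take $9\delta$--far from
$F_\alpha$. Let $V$ be a finite set that approximates in the same way the
positions at time $t$ on the way to $E \cup \{o\}$.

The element $h = T_\alpha^nT_\beta^m$ fixes $P$ and preserves $F_\alpha$.
If some product exceeds $t + \delta$, then $d(hu,v) \leq 3\delta$ for some
$u \in U$ and $v \in V$. A geodesic from $hu$ to $v$ misses $F_\alpha$. So
all its vertices cut $\alpha$, and the annular distance $d_\alpha(hu,v)$
is bounded. But $d_\alpha(hu,u)$ is at least $n$ minus a constant, for
every $m$. As $U$ and $V$ are finite, this bounds $n$.
\end{proof}

The projection from $X$ to the curve complex is coarsely onto and sends
geodesics to unparametrized quasi-geodesics~\cite{MM}. By a theorem of
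Dowdall and Taylor~\cite[Section~3]{DT}, the endpoints of rays with
unbounded projection then form a subspace $\calE \subset \bdy X$
homeomorphic to the boundary of the curve complex. It is $G$--invariant
and misses every $\Lambda_\alpha$. By Gabai's theorem~\cite{Gabai} it is
path connected.

Call a point of $\Lambda_\alpha$ \emph{accessible} if it is the end of a
path otherwise lying in $\calE$. Such points exist. Indeed, let
$\phi \in G$ be supported on $Y_\alpha$ and pseudo-Anosov there, and let
$\gamma$ be a path in $\calE$ from a point to its image under $\phi$. By
north--south dynamics the concatenation of the $\phi^k\gamma$, $k \geq 0$,
converges to the attracting point of $\phi$, which lies in
$\Lambda_\alpha$.

\begin{proposition}\label{Prop:Pants}
The pants graph $X$ has generic detours.
\end{proposition}

Building boundary paths from translates of finitely many models is a
device also used in~\cite{ChH}. Moving paths by twisting is used
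in~\cite{Wright}.

\begin{proof}
Take an edge path that is a line from $x$ to $y$. For each edge list the
curve common to its two ends. If consecutive edges give the same curve,
insert the other curve of the vertex between them. We obtain curves
$\alpha_i$ such that $P_i = \{\alpha_i,\alpha_{i+1}\}$ runs along the
line, visiting each vertex once or twice. The triples
$(\alpha_{i-1},\alpha_i,\alpha_{i+1})$ lie in finitely many $G$--orbits,
independent of $x$ and $y$.

For one triple $(\alpha^-,\alpha,\alpha^+)$ in each orbit, fix a model
path from an accessible point of $\Lambda_{\alpha^-}$ to one of
$\Lambda_{\alpha^+}$, with interior in $\calE$. It misses
$\Lambda_\alpha$. Let $e_i$ be the image of a model under an element
carrying its triple to $(\alpha_{i-1},\alpha_i,\alpha_{i+1})$.

Let $\xi \in \Lambda_{\alpha_{i+1}}$ be the end of $e_i$, and let
$\xi' \in \Lambda_{\alpha_i}$ be the start of $e_{i+1}$. The triples
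$(\alpha_i,\alpha_{i+1},\xi)$ lie in finitely many orbits, as do the
triples $(\alpha_i,\alpha_{i+1},\xi')$. The stabilizer of the two curves
is generated by their twists $T_i$ and $T_{i+1}$. The first fixes $\xi'$
and the second fixes $\xi$. Hence the quadruples
$(\alpha_i,\alpha_{i+1},\xi,\xi')$ also lie in finitely many orbits. So we
can connect $\xi$ to $\xi'$ by a translate $v_i$ of one of finitely many
further models.

For integers $n_i$, let $c_i$ be $T_i^{n_i}(e_i)$ followed by
$T_i^{n_i}T_{i+1}^{n_{i+1}}(v_i)$. The endpoints match. Since there are
finitely many models, $c_i$ is uniformly short at $P_i$. For the same
reason $\depth_{P_i}(\cdot,\alpha_i)$ is uniformly bounded on $e_i$. Split
$v_i$ into two subsets, according to which of the two depths is smaller.
Apply Lemma~\ref{Lem:Twist} to $e_i$ and to these subsets. This places
three lower bounds on each $n_i$, independent of the other exponents.
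Choose $n_i$ above them.
\end{proof}

\section{The boundary is a uniform N\"obeling curve}\label{Sec:Boundary}

Let $X$ satisfy the hypotheses of Theorem~\ref{Thm:Main}. Then $\bdy X$ is
separable. In this section constants depend only on $X$.

\begin{lemma}\label{Lem:PA}
The boundary $\bdy X$ satisfies \textup{(P)} and \textup{(A)}.
\end{lemma}

\begin{proof}
Take $P_i$ and $c_i$ from Definition~\ref{Def:Detours}, indexed so that
$P_0$ is closest to $o$. Put $r_i = e^{-\nu d(o,P_i)}$. There are
constants $C_0$ and $\mu<1$ with $r_i \leq C_0\mu^{|i|}d(x,y)$. After
increasing $C_0$, Equation~\eqref{Eqn:Base} gives the following.
\begin{itemize}
\item The path $c_i$ lies within $C_0r_i$ of $x$ if $i \leq 0$, and of $y$
if $i \geq 0$.
\item We have $d(c_i,E) \geq r_i/C_0$.
\item For every $\varepsilon$, the path $c_i$ can be cut into subpaths of
diameter at most $\varepsilon r_i$, whose number is bounded in terms of
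$\varepsilon$.
\end{itemize}
So there is a constant $k \geq 2$ such that any $x$ and $y$ are connected
by a chain of $k$ steps, each at most $d(x,y)/2$. Apply this to each step
and iterate, as in~\cite{BM}. By completeness the chains converge to a
path of size at most $C_1d(x,y)$, with $\theta = \log 2/\log k$. This is
(P).

Now cut each $c_i$ using $\varepsilon = 1/(2C_0C_1)$, and replace each
subpath by a path from (P). The new $c_i$ has size at most a constant
times $r_i$, and is $r_i/2C_0$--far from $E$. The concatenation of these
paths satisfies (A).
\end{proof}

The next lemma is a version of the formula $\dim(Z \times I) = \dim Z+1$;
compare~\cite{DrSm}.

\begin{lemma}\label{Lem:D}
The boundary $\bdy X$ satisfies \textup{(D)}.
\end{lemma}

\begin{proof}
Let $y_t(z)$ be the position at time $t$ on a ray from $o$ to
$z \in \bdy X$. For $x \in X$ choose $\pr(x) \in \bdy X$ whose ray passes
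near $x$. Choose $D$ so that $d(y_t(z),y_{t'}(z')) \leq D$ whenever
$d(z,z') \leq e^{-\nu t}$ and $|t-t'| \leq 1$. Fix a three-colored
partition of $X$ for this $D$. Let $g \colon X \to X$ send each of its
sets to a point of that set. Then $g$ has bounded displacement, and takes
at most three values on any set of diameter at most $D$.

Pull this partition back by $y_t$. For every small $r$ we get a
three-colored partition of $\bdy X$ with mesh $O(r)$, in which pieces of
one color are at least $r$ apart. Fix $r$ and let
$\chi \colon \bdy X \to \ZZ/3$ be the coloring. Let
$\omega(z,z') \in \{0,\pm 1/3\}$ be congruent to $(\chi(z')-\chi(z))/3$
modulo one. Its coboundary
\[
u(z_0,z_1,z_2) = \omega(z_1,z_2) - \omega(z_0,z_2) + \omega(z_0,z_1)
\]
is alternating and integer valued. It vanishes unless all three colors
occur.

We first show that $u$ has a bounded integer primitive at a finer scale.
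Choose $t_1$, with $e^{-\nu t_1}$ comparable to $r$, so that
$\pr \circ g \circ y_t$ moves points less than $r/100$ for $t \geq t_1$.
Let $t_2 - t_1$ be a large integer constant and put $r' = e^{-\nu t_2}$.
Define
\[
v(x_0,x_1,x_2) = u(\pr gx_0, \pr gx_1, \pr gx_2)
\]
if all three $gx_i$ are at least $(t_1+t_2)/2$ from $o$, and $v=0$
otherwise. This is an alternating function of the $gx_i$. So its
coboundary vanishes on quadruples of diameter at most $D$.

Consider cochains on tuples in $\bdy X$ of diameter at most $r'$. We have
$y_{t_1}^*v = 0$ and $y_{t_2}^*v = (\pr \circ g \circ y_{t_2})^*u$. Apply
the prism operator to each pair $(y_t,y_{t+1})$ with $t_1 \leq t<t_2$, and
then to $\pr \circ g \circ y_{t_2}$ and the identity. This expresses $u$
as the coboundary of a cochain $b$. Here $b(z,z')$ is a signed sum of
boundedly many values of $u$ on triples within $r/10$ of $z$. Thus
$\beta = \omega - b$ is a bounded cocycle, congruent to $\omega$ modulo
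one.

A three-colored partition at a finer scale gives a partition of unity
$\psi_j$ with these properties: the supports have diameter at most $r'/4$,
at most three $\psi_j$ are nonzero at any point, and the Lipschitz
constants are $O(1/r)$. Pick $z_j$ in the support of $\psi_j$ and put
\[
\vartheta(z) = \chi(z)/3 + \sum_j \psi_j(z)\,\beta(z,z_j)
\in \mathbb{R}/\ZZ .
\]
If $d(z,z') \leq r'/4$, the cocycle identity gives
\[
\vartheta(z') - \vartheta(z)
= \sum_j \big(\psi_j(z')-\psi_j(z)\big)\beta(z,z_j) = O(d(z,z')/r).
\]

Recolor $z$ by a $k$ for which $k/3$ is nearest to $\vartheta(z)$. Suppose
a color $k$ was absent within $r/10$ of $z$. Then the terms $b(z,z_j)$
vanish, so $\vartheta(z)$ lies in the short arc between the other two
colors, and $z$ is not recolored $k$. Hence each $z$ is within $r/10$ of a
unique old piece having its new color. Assign $z$ to that piece. The new
partition has mesh $O(r)$. On a set whose diameter is a small multiple of
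$r$, the function $\vartheta$ varies by less than $1/3$. Such a set meets
at most two new colors, and one piece of each.
\end{proof}

\section{Wiring lemmas}\label{Sec:Wires}

From now on $Z$ is a $(C,\theta)$--curve, and constants depend only on $C$
and $\theta$ unless we say otherwise. A set is \emph{$\delta$--sparse} if
it is a union of compact sets that are pairwise at least $\delta$ apart.

\begin{lemma}[Avoidance]\label{Lem:Avoid}
There is a constant $K \geq 100C$ as follows. Let $W$ be $\delta$--sparse,
with $\delta \leq 1/K$, and let $0<t \leq \delta/K$.
\begin{enumerate}
\item Every point is within $Kt$ of a point at distance at least $t$ from
$W$.
\item Let $\gamma$ have size at most $Lt$ and endpoints at least $t$ from
$W$. Then there is a path with the same endpoints that stays within $Kt$
of $\gamma$ at all times and at least $t/K$ from $W$. Its size is at most
$L't$, where $L'$ depends only on $L$.
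\end{enumerate}
\end{lemma}

We say that the new path is $\gamma$ \emph{pushed off $W$ at level $t$}.

\begin{proof}
Each construction below takes place in a ball of radius $O(t)$. For large
$K$, at most one compact constituent $E$ of $W$ comes within $t$ of that
ball. Given $x$, use connectedness to find $x'$ with $d(x,x') = 2Ct$. The
path from $x$ to $x'$ given by (A) has a point at distance $Ct$ from $x$,
and this point is at least $t$ from $E$. This proves (1). For (2), cut
$\gamma$ into subpaths of size at most $t$, move the cut points as in (1),
and connect consecutive ones using (A). The result is at least $t/2C$ from
$W$.
\end{proof}

\begin{lemma}[Wiring]\label{Lem:Wiring}
For every sufficiently small $\eta$ there are $t \leq \eta$ and
$\delta \leq t/100$, both constant multiples of $\eta$, as follows. Let
$\Gamma$ be a countable graph without loops. Let
$\gamma \colon \Gamma \to Z$ send each edge to a path of size at most
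$L\eta$. Then there are a subdivision $\Gamma'$ and a map
$w \colon \Gamma \to Z$ within $\eta$ of $\gamma$ with these properties.
\begin{enumerate}
\item Under $w$, edges of $\Gamma'$ have diameter at most $\eta$. Edges of
$\Gamma$ have size at most $L'\eta$, where $L'$ depends only on $L$.
\item Each vertex $v$ of $\Gamma'$ is mapped at least $10t$ from the other
vertices, and from the edges not containing $v$.
\item If points of distinct edges of $\Gamma'$ are mapped within $\delta$
of each other, then both are mapped within $t$ of a common endpoint of
these edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r$ be a small constant multiple of $\eta$. Subdivide so that edges
have size at most $r$. Choose the points $w(v)$ one at a time, within $Kr$
of $\gamma(v)$ and at least $r$ from the earlier ones. For each edge, join
its two new endpoints and push the path off all the other $w(v)$ at level
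$r/K$. Put $t = r/20K^2$ and $r' = t/K^3$.

Now treat the edges one at a time, keeping a compact set $E$, initially
empty. Move the endpoints of the current path by at most $Kr'$, so that
they are at least $r'$ from $E$. Push the path off $E$ at level $r'$, and
add it to $E$. Then join its ends back to the two vertices. These last two
segments stay within $t/10$ of the vertices and are not added to $E$.

The path has moved by less than $t$, so (2) holds. Put $\delta = r'/2K$.
If points of distinct edges are within $\delta$, one of them lies on an
end segment. So both are within $t$ of a vertex, and by (2) this vertex
belongs to both edges.
\end{proof}

\section{Lifting a graph}\label{Sec:Lifting}

A path is \emph{$n$--safe in} a set $U$ if it is a concatenation of at
most $n$ paths $\beta$, each satisfying $|\beta| \leq t$ and
$N_t(\beta) \subset U$ for some $0< t \leq 1/10$. The number $t$ may
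depend on $\beta$.

\begin{proposition}\label{Prop:Lift}
Let $H$ be a connected countable graph, and let $q$ map its vertices to a
dense subset of $Z$. Suppose $A \geq 2$ and $B \geq 1$ satisfy:
\begin{itemize}
\item[(i)] adjacent vertices have images within $B$, and
\item[(ii)] vertices with images within $1$ are connected by an edge path
of length at most $A$ whose image has diameter at most $B$.
\end{itemize}
Then there are a continuous $f \colon Z \to H$ and constants
$D = D(C,\theta,B)$ and $r_* = r_*(C,\theta,B,A)>0$ such that:
\begin{enumerate}
\item $d(q(x),z) \leq D$ whenever $x$ is a vertex nearest to $f(z)$;
\item balls of radius $r_*$ have images of diameter at most $40$;
\item the preimage of every vertex has nonempty interior;
\item if $d_H(f(z),f(z')) \leq 2$, then $z$ and $z'$ are connected by a
path that is $(D\log A)$--safe in $f^{-1}(N_{20}(f(z)))$.
\end{enumerate}
\end{proposition}

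We make the fibers of $f$ connected by laying wires on which $f$ is
constant, an idea going back to Walsh~\cite{Walsh}. To get the bound in
(4) we do this at about $\log A$ scales, and never alter a wire once it is
laid.

\subsection*{The first map}
Call an embedded oriented edge path in $H$ \emph{admissible} if its length
is between $1$ and $A$ and its image under $q$ has diameter at most $B$.
Edges are admissible, as are subpaths of admissible paths. By (ii), (P)
and density, vertices with boundedly close images are connected by a
bounded number of admissible paths. In this subsection and the next,
bounds may depend on $B$ but not on $A$.

Let $\Gamma$ have the vertices of $H$, and one edge for each admissible
path. Map $\Gamma$ to $Z$ by $q$, joining the images of adjacent vertices.
Apply Lemma~\ref{Lem:Wiring} with a fixed $\eta$. We get constants $t$ and
$\delta$, a \emph{hub} $h_x \in Z$ for each vertex $x$, and a path $w_P$
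for each admissible $P$.

Take the partition given by (D) at scale $r_1 = \delta/10C$, and label its
pieces by vertices of $H$.
\begin{itemize}
\item A piece meeting $N_{3t}(h_x)$ is a \emph{hub piece}, labeled $x$.
\item Any other piece within $\delta/10$ of some $w_P$ is a
\emph{$P$--piece}, labeled by the terminal vertex of $P$. By
Lemma~\ref{Lem:Wiring}(3) this $P$ is unique.
\item Each remaining piece gets a label whose image under $q$ is within
$1$ of it.
\end{itemize}

Let $\mathcal{N}$ be the graph whose vertices are the pieces, two being
adjacent if they are within $r_1$. Map $\mathcal{N}$ to $H$ by the labels,
as follows. An edge with equal labels is collapsed. An edge from a hub
piece labeled $x$ to a $P$--piece, where $P$ starts at $x$, is sent along
$P$. Any other edge is sent along a bounded number of admissible paths.

Normalizing the functions $\max\{0, 1-4d(\cdot,U)/r_1\}$, one for each
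piece $U$, gives a map $Z \to \mathcal{N}$. It sends each set of diameter
at most $r_1/2$ into one closed edge, with bounded Lipschitz constant. Let
$f \colon Z \to H$ be the composition. Then $f = x$ on $N_{2t}(h_x)$, and
$f$ maps $N_{r_1/4}(w_P)$ into $P$.

Let $\calT$ be the universal cover of $H$, and let $\tZ \to Z$ be its
pullback by $f$. Over a set of diameter at most $r_1/2$ this covering
splits into sheets, indexed by the lifts of the relevant edge of
$\mathcal{N}$. Define the distance between two points of $\tZ$ to be their
distance in $Z$ if that is at most $r_1/8$ and they share a sheet, and
$r_1/8$ otherwise. Then $\tZ \to Z$ is an isometry on small balls. So (P)
and Lemma~\ref{Lem:Avoid} hold in $\tZ$ at small scales. Sizes of paths
are measured in $Z$.

We also write $f$ for the $\pi_1(H)$--equivariant lift $\tZ \to \calT$.
Each vertex $x$ of $\calT$ has a hub $h_x \in \tZ$. Each lift of an
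admissible path $P$ has a lifted $w_P$, running between the hubs of its
ends, and $f$ maps the $r_1/10$--neighborhood of this $w_P$ into that
lift.

\subsection*{Stages}
A \emph{stage} with parameters $(\rho,r,L,n)$ consists of the following
equivariant data.
\begin{itemize}
\item A map $f \colon \tZ \to \calT$ with
$d(f(a),f(b)) \leq \rho\, d(a,b)/r$ whenever $d(a,b) \leq r$.
\item A \emph{frozen set} $\Phi_x \subset f^{-1}(x)$ for each vertex $x$.
We put $\Phi = \bigcup \Phi_x$.
\item A collection of fans, such that every point of $\tZ$ is the base of
a fan and every edge of $\calT$ lies in the tree of a fan.
\end{itemize}
A \emph{fan} based at $z$ has a simplicial subtree $T \subset \calT$ of
diameter at most $\rho$. For each vertex $x$ of $T$ it has a \emph{stem}
$\gamma_x$ starting at $z$, and a \emph{tail} $\tau_x$ starting at the end
of $\gamma_x$. Both have size at most $Lr$, and we require:
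\begin{itemize}
\item[(F1)] $f$ maps $N_r(\gamma_x)$ into $T$, and $N_r(\tau_x)$ to $x$;
\item[(F2)] the end $\zeta$ of $\tau_x$ has $N_r(\zeta) \subset \Phi_x$,
and is connected to $h_x$ by a path that is $n$--safe in $\Phi_x$;
\item[(F3)] unless $T$ is a point, $N_r(\gamma_x)$ misses $\Phi$.
\end{itemize}

\begin{lemma}\label{Lem:First}
There is a stage with $\rho = O(A)$ and with $1/r$, $L$ and $n$ bounded.
After projecting to $H$ and $Z$, the map $q$ sends the vertices of each
tree boundedly close to the base of its fan.
\end{lemma}

\begin{proof}
Use the map $f$ above. Put $r_2 = r_1/10$, $t_0 = r_2/K^3$,
$r = t_0/K^3$ and $\Phi_x = N_r(h_x)$. If $z$ is within $t_0$ of $h_x$,
take $T = \{x\}$ and a constant stem, and join $z$ to $h_x$ for the tail.

Otherwise let $\beta$ be a path of bounded size from $z$ to a hub $h_v$.
Let $T$ be the smallest subtree containing $f(N_{r_2}(\beta))$. It lies in
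a connected union of boundedly many lifted admissible paths. This gives
the bounds on its diameter and its location. It also shows that, for each
vertex $x$ of $T$, the segment $[v,x]$ is a concatenation of boundedly
many lifted admissible paths $P$.

Follow $\beta$ and then the corresponding $w_P$ to $h_x$. Join $h_x$ to a
point within $Kt_0$ of it and at least $t_0$ from all hubs. Push the whole
path off the hubs at level $t_0$. This is the stem. For the tail, join its
end to $h_x$. Conditions (F1)--(F3) follow from the properties of $f$
listed above. Finally, if $\beta$ is chosen to traverse $w_P$ for an edge
$P$, then $T$ contains that edge.
\end{proof}

\subsection*{Refining a stage}

\begin{lemma}\label{Lem:Refine}
There are constants $M_0 \geq 2$ and $L_0$, and a function $F$, as
follows. Consider a stage $(\rho,r,L,n)$ with $\rho \geq 8$ and with $r$
no larger than in Lemma~\ref{Lem:First}. Put $r' = r/M_0$ and
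$n' = n+F(L)$. Then there are stages with parameters
\[
(\rho,\, r',\, L_0,\, n') \qquad\text{and}\qquad
(\rho/2,\, r',\, F(L),\, n').
\]
The tree of each new fan lies in the tree of an old fan, and the two bases
project within $(2L+1)r$ of each other in $Z$.
\end{lemma}

We call these the \emph{short} and the \emph{narrow} refinement. They use
the same map and differ only in their fans.

\begin{proof}
Put $M = K^4$, $\kappa = \rho/100$ and $\eta = r/100M$. Thus points within
$M\eta$ have images under $f$ within $\kappa$. Let $\delta$ be given by
Lemma~\ref{Lem:Wiring} for this $\eta$. Set
\[
t_1 = \delta/M^2,\quad \delta_1 = t_1/M,\quad
\delta_0 = \delta_1/M^{100},\quad t_0 = \delta_0/M,\quad r' = t_0/M .
\]
All of these are constant multiples of $r$.

\emph{The wires.} Select countably many fans whose translates have
$\eta$--dense bases, and trees covering $\calT$. For each selected fan and
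each ordered pair $x,x'$ of vertices of its tree, form the \emph{route}
$\omega$ that traverses $\gamma_{x'}$ backwards, then $\gamma_x$, then
$\tau_x$. Its \emph{label} is $x$.

Project the routes to $Z$ and apply Lemma~\ref{Lem:Wiring} to this
disjoint union of intervals. Lift the result. Every translate of a route
$\omega$ now has a \emph{wire} $w$ within $\eta$ of it. Distinct wires are
at least $\delta$ apart. Indeed, by Lemma~\ref{Lem:Wiring}(3), two close
points project to the same path, with a subpath of diameter at most
$2\eta$ between them; this subpath lifts within one sheet. So the union
$W$ of the wires is $\delta$--sparse. From now on, translates of selected
fans also count as selected.

\emph{The new map.} Put
$\lambda(t) = \kappa\max\{0,\log_M(t/\delta_0)\}$. Suppose $a$ is within
$\delta/3$ of a wire $w$ with label $x$. Let $f'(a)$ be the point nearest
to $f(a)$ in the closed ball of radius $\lambda(d(a,w))$ about $x$.
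Elsewhere put $f' = f$.

In the first case $f(a)$ and $x$ lie in one tree, of diameter at most
$\rho = \lambda(\delta_1)$. So $f' = f$ outside $N_{\delta_1}(W)$. Also
$f' = x$ on $N_{\delta_0}(w)$. The projection to a ball in $\calT$ is
$1$--Lipschitz in the point and in the radius. Hence at scale $r'$ the map
$f'$ has Lipschitz constant at most
$\rho/r + \kappa/\delta_0 \leq \rho/2r'$.

By (F1) and (F3), a point of $\Phi$ near a wire is already mapped to the
label of that wire. So $f' = f$ on $\Phi$. Let $\Phi'_x$ be the union of
$\Phi_x$ and the $r'$--neighborhoods of the wires labeled $x$.

Every point of such a wire satisfies (F2) for the new stage. To see this,
follow the wire to its end, join that end to the end $\zeta$ of the route
inside $N_r(\zeta)$, and continue along the old safe path. This adds a
number of subpaths bounded in terms of $L$. All new tails will end on
wires.

\emph{Trivial fans.} Let $a \in \tZ$. If $d(a,W)<t_1$, let $w(s_0)$ be a
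nearest point of $W$. Let $\omega$ and $x$ be the route and the label of
$w$. Suppose that $d(a,w)<t_0$, or that $\omega(s_0)$ lies on the tail.
Join $a$ to $w(s_0)$. Then $f' = x$ on the $r'$--neighborhood of this
path. Use it as the tail of a fan with tree $\{x\}$ and constant stem.

\emph{Leaving the wires.} For every other $a$ we choose three things: a
selected fan with tree $T$; a point $b$ on one of its stems; and a path
from $a$ to a point $a_1$, where $d(a_1,W) \geq t_1$ and
$d(a_1,b) \leq 2\eta$. We put $y = f(b)$.

If $d(a,W) \geq t_1$, take $a_1 = a$, and let $b$ be the base of a
selected fan within $\eta$ of $a$.

Otherwise $t = d(a,w)$ lies in $[t_0,t_1)$ and $\omega(s_0)$ is on a stem.
Use the fan of $\omega$. Let $\mathcal{B}$ be the closed ball of radius
$\lambda(t)$ about $x$. For the short refinement put $s_1 = s_0$. For the
narrow one let $s_1 \geq s_0$ be the first time at which
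$f(\omega(s_1)) \in \mathcal{B}$. This occurs no later than the end of
$\gamma_x$, where $f = x$. Put $b = \omega(s_1)$.

Choose $a^*$ within $Kt$ of $w(s_1)$ and at least $t$ from $W$. Choose
$a_1$ within $Kt_1$ of $a^*$ and at least $t_1$ from $W$. The \emph{first
leg} joins $a$ to $w(s_0)$, follows $w$ to $w(s_1)$, and joins that point
to $a^*$. The \emph{second leg} joins $a^*$ to $a_1$. Push both legs off
$W$ at level $t$.

\emph{Reaching a label.} For the short refinement let $T' = T$. For the
narrow one let $T'$ be spanned by the vertices of $T$ within $\rho/4$ of
$y$. It has diameter at most $\rho/2$. Since $\rho \geq 8$, it contains
every point of $T$ within $3\kappa$ of $y$.

Let $x'$ be a vertex of $T'$. Some route of our fan has label $x'$ and
passes through $b$. So its wire $w'$ has a point $c$ within $\eta$ of $b$.
For $j = 0,1$ choose $c_j$ within $Kt_j$ of $c$ and at least $t_j$ from
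$W$. The \emph{third leg} joins $a_1$ to $c_1$ and is pushed off $W$ at
level $t_1$. The \emph{fourth leg} joins $c_1$ to $c_0$ and is pushed off
$W$ at level $t_0$.

The new stem is the concatenation of the legs. The new tail joins $c_0$ to
$c$. Its $r'$--neighborhood lies in $N_{\delta_0}(w')$, where $f' = x'$.

\emph{Verification.} All these paths have size at most a constant times
$r'$, except for the first leg in the narrow case. That leg has size at
most $F(L)r'$, for a suitable $F$. The $r'$--neighborhood of the new stem
lies within $M\eta$ of old stems of our fan, and it misses $N_{r'}(W)$.
This gives (F3).

It also shows that $f$ maps this neighborhood into $T$. Near the first two
legs only $w$ alters $f$. Near the third leg no wire does, and near the
fourth only $w'$ does. Both labels lie in $T$, so $f'$ also maps the
neighborhood into $T$. This is (F1) for the short refinement.

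For the narrow refinement we must check that the values lie in $T'$.
\begin{itemize}
\item As $\calT$ is a tree, $f(\omega(s))$ projects to the same point $y$
of $\mathcal{B}$ for all $s \in [s_0,s_1]$. Near the first leg the
distance to $w$ lies in $[t/M,Mt]$. So the radius used there is within
$\kappa$ of $\lambda(t)$. Also $f$ is within $\kappa$ of some such
$f(\omega(s))$. Hence $f'$ is within $2\kappa$ of $y$.
\item Near the second leg, $f$ is within $\kappa$ of $y \in \mathcal{B}$
and the radius is at least $\lambda(t)-\kappa$. Hence $f'$ is within
$3\kappa$ of $y$.
\item Near the last two legs, $f$ is within $\kappa$ of $y$, and $f'$ lies
on the segment from $f$ to $x'$. Both ends of this segment are in $T'$.
\end{itemize}

It remains to cover a given edge of $\calT$. Take a selected fan whose
tree contains it, and let $x$ be one of its ends. Let $b$ be the end of
$\gamma_x$, so that $y = x$. Choose $a = a_1$ within $Kt_1$ of $b$ and at
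least $t_1$ from $W$. The construction gives a fan whose tree contains the
edge. Finally, include all translates of the new fans.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Lift}]
Start with Lemma~\ref{Lem:First}, increasing $\rho$ to $8 \cdot 2^m$ with
$1 \leq m = O(\log A)$. Perform a short refinement followed by a narrow
one, and repeat this $m$ times in all. After the first refinement, $L$ is
always $L_0$ or $F(L_0)$. So the last stage has $\rho = 8$, bounded $L$,
and $n = O(\log A)$. Its map descends to $f \colon Z \to H$.

The scales decrease geometrically, so the bases of nested fans drift by a
bounded amount. This gives (1). The Lipschitz bound gives (2), and (F2)
gives (3).

By (F1) and (F2), the base of a fan is connected to the hub of any vertex
of its tree $T$ by a path that is $O(\log A)$--safe in $f^{-1}(T)$. In
(4), let $x$ and $x'$ be vertices nearest to $f(z)$ and $f(z')$. Fans at
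$z$ and $z'$ connect these points to $h_x$ and $h_{x'}$. At most three
edges lead from $x$ to $x'$. For each, a fan containing that edge connects
the hubs of its ends. All the trees used project within $20$ of $f(z)$.
\end{proof}

\section{Uniqueness}\label{Sec:Unique}

Suppose $Z$ has diameter one. A \emph{gauge} is a $1$--Lipschitz function
$s \colon Z \to (0,1]$. Define
\[
d_s(x,y) = \inf \sum_i \frac{|\beta_i|}{\min_{\beta_i} s},
\]
taking the infimum over finite concatenations of paths $\beta_i$ from $x$
to $y$. Then
\begin{align}
d_s(x,y) &\geq \tfrac23 \min\{d(x,y)/s(x),\ 1/2\}, \label{Eqn:Lower}\\
d_s(x,y) &\leq 2C\,d(x,y)/s(x)
\quad\text{if } d(x,y) \leq s(x)/2C. \label{Eqn:Upper}
\end{align}
For the first, consider the $\beta_i$ up to the first one that leaves
$N_{s(x)/2}(x)$. For the second use (P).

\begin{lemma}\label{Lem:Gauge}
The space $(Z,d_s)$ is a $(C',\theta)$--curve, with $C'$ independent of
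$s$.
\end{lemma}

\begin{proof}
The $d_s$--size of a path $\beta$ is at most $|\beta|/\min_\beta s$. This
gives (P). Near any $x$ the metrics $d_s$ and $d/s(x)$ are uniformly
comparable, which gives (A). The bound on the diameter follows from
\eqref{Eqn:Lower}.

For (D), consider the layers $\{2^{-k-1}<s \leq 2^{-k}\}$. On each layer
(D) holds for $d_s$, with a uniform constant $C''$. Distinct layers of the
same parity are at least $1/3$ apart. So (D) holds on the union of the
even layers, and on the union of the odd ones. Partition the even part at
scale $r$ and the odd part at scale $(2C''+5)r$. Whenever an even piece is
within $r$ of some odd pieces, merge it into one of them.

Consider a set of diameter at most $r$. If it meets an unmerged even piece
then it misses the odd part, so it meets at most two pieces. Otherwise
each piece it meets has its odd core within $(C''+1)r$ of the set. Again
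there are at most two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Unique}]
Let $Z$ and $Z'$ be $(C,\theta)$--curves of diameter one. Let $Z_n$ be $Z$
for even $n$ and $Z'$ for odd $n$. Let $V_n \subset Z_n$ be countable and
dense, depending only on the parity of $n$.

We construct gauges $s_n$ on $Z_n$ and maps
$q_n \colon V_{n+1} \to V_n$. Write $d_n = d_{s_n}$. Let $H_n$ be the
graph on $V_n$ in which points are adjacent when $d_n \leq 1$. By (P), it
is connected, and a bound on $d_n$ gives a bound on distance in $H_n$. We
require $q_n$ to satisfy the hypotheses of Proposition~\ref{Prop:Lift} for
the graph $H_{n+1}$ and the space $(Z_n,d_n)$, with constants $A_n$ and
$B_n$. To begin, put $s_0 = s_1 = 1$ and let $q_0$ be any bijection. This
is allowed because $H_1$ and $(Z_0,d_0)$ are bounded.

Given $q_n$, take $f \colon Z_n \to H_{n+1}$ from the proposition. Let
$q_{n+1}(u)$ be a vertex nearest to $f(u)$. Define the gauge
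\[
s_{n+2}(z) = \tfrac12 \sup\{t \leq s_n(z) : \diam f(N_t(z)) \leq 40\},
\]
where balls are taken in the original metric. By conclusion (3) of the
proposition, $q_{n+1}$ is onto.

We check (i). Adjacent vertices of $H_{n+2}$ are connected by a path of
$d_{n+2}$--size at most two. Cut it into boundedly many subpaths of size
at most $1/10$. By \eqref{Eqn:Lower} each has image under $f$ of diameter
at most $40$. So (i) holds with a bound depending only on $C$ and
$\theta$.

We check (ii). If $d_{n+1}(q_{n+1}u,q_{n+1}v) \leq 1$ then $f(u)$ and
$f(v)$ are within two. Take the safe path from conclusion (4). Let $\beta$
be one of its subpaths, with parameter $t$ and initial point $z$. By
\eqref{Eqn:Lower} its size in the original metric is at most $2ts_n(z)$.
By \eqref{Eqn:Upper} we have $s_{n+2} \geq ts_n(z)/8C$ along $\beta$. So
its $d_{n+2}$--size is at most $16C$. Hence the safe path is shadowed,
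arbitrarily closely, by an edge path in $H_{n+2}$ of length
$O(D\log A_n)$. The image of this edge path under $q_{n+1}$ has diameter
at most $44$.

Thus for $n \geq 1$ we may take $B_n$ to be a constant. Then
$A_{n+1} \leq D'\log A_n$ for a constant $D'$ and all $n \geq 1$, so the
$A_n$ are bounded. Conclusions (1) and (2) now give constants $c>0$ and
$D$ with
\begin{equation}\label{Eqn:Step}
c\,s_n \leq s_{n+2} \leq s_n/2
\qquad\text{and}\qquad
d_n(q_nq_{n+1}u,\,u) \leq D
\end{equation}
for all $n$ and $u$.

Let $Y$ be the disjoint union of the $H_n$ for even $n$, with a vertical
edge from each $(u,n)$ to $(u,n+2)$. Define $Y'$ in the same way for odd
$n$. We claim that $(u,n) \mapsto (u,s_n(u))$ is a quasi-isometry from $Y$
to $\Con(Z)$. By \eqref{Eqn:Lower} and \eqref{Eqn:Step} it is coarsely
Lipschitz and coarsely onto. As the cone is roughly geodesic, it suffices
to show that vertices with boundedly close images are boundedly close.

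Let these be $(u,n)$ and $(v,m)$, with $m \geq n$. For some bounded $R$ we
have $d(u,v) \leq Rs_n(u)$ and $s_n(u) \leq Rs_m(v)$. Hence
$s_n(v) \leq R(R+1)s_m(v)$, which bounds $m-n$. If $2^k \geq 2CR$ and
$n \geq 2k$, then $u$ and $v$ are equal or adjacent in $H_{n-2k}$, by
\eqref{Eqn:Upper}. If $n<2k$, use the finite diameter of $H_0$. This
proves the claim. Likewise $Y'$ is quasi-isometric to $\Con(Z')$.

Put $\Psi(u,n) = (q_{n-1}u,\,n-1)$ for $n \geq 1$, and send $H_0$ to a
vertex of $H_1$. Then $\Psi$ exchanges $Y$ and $Y'$. By (i) it sends
horizontal edges to boundedly close pairs. By \eqref{Eqn:Step}, the vertex
$\Psi^2(u,n)$ is a bounded horizontal distance from $(u,n-2)$. So $\Psi^2$
is boundedly close to the identity. It also follows that $\Psi(u,n-2)$ is
close to $\Psi^3(u,n)$, and hence to $\Psi(u,n)$. Thus $\Psi$ is coarsely
Lipschitz and is its own coarse inverse, so the cones are quasi-isometric.
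The last statement follows from Theorem~\ref{Thm:BS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
By Lemmas~\ref{Lem:PA} and~\ref{Lem:D} both boundaries are uniform
N\"obeling curves. By Theorem~\ref{Thm:Unique} their cones are
quasi-isometric. Apply Theorem~\ref{Thm:BS}.
\end{proof}

\appendix
\section{The asymptotic dimension of the pants graph}

\begin{proposition}\label{Prop:Asdim}
The pants graph $X$ of the five-punctured sphere has asymptotic dimension
at most two.
\end{proposition}

We use the Hurewicz theorem of Bell and Dranishnikov~\cite{BD}. Suppose a
geodesic space has a Lipschitz map to a space of asymptotic dimension one.
Suppose that for each $R$ the preimages of $R$--balls have asymptotic
dimension at most one, uniformly. Then the domain has asymptotic dimension
at most two.

\begin{proof}
Forget a puncture $p$. This gives a Lipschitz map from $X$ to the Farey
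graph, which has asymptotic dimension one~\cite{BF}. It also gives a
homomorphism from $G$ onto the pure mapping class group of the
four-punctured sphere. Its kernel $\Pi$ is free of rank three.

Let $\alpha$ enclose $p$ and one other puncture. Take $o \in F_\alpha$ and
put $\|g\| = d(o,go)$. The stabilizer $G_\alpha$ maps onto the quotient,
with kernel $\langle T_\alpha\rangle$, and $F_\alpha$ maps isomorphically
to the Farey graph. So $G = \Pi G_\alpha$, and the preimage of a ball lies
in a bounded neighborhood of a translate of $\Pi o$. It suffices to show
that $\Pi o$ has asymptotic dimension at most one.

Call a subset of $\Pi$ \emph{thin} if $\|\cdot\|$ is bounded on the union
of the segments from $1$ to its elements, in the Cayley tree of $\Pi$.
Finite sets are thin. So are cyclic groups with bounded orbits, and finite
unions and products of thin sets.

Suppose curves $\gamma$ and $\gamma'$ become isotopic and essential when
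$p$ is forgotten. Then $\{T_\gamma^nT_{\gamma'}^{-n}\}_{n \in \ZZ}$ is
thin. If the curves are disjoint, this set is a cyclic group of
multitwists. In general a generic isotopy crosses $p$ finitely often, each
time producing a disjoint curve, and the product telescopes.

Call $U \subset G$ \emph{gentle} if $\|\cdot\|$ is bounded on $U$ and
$\{uau^{-1} : u \in U\}$ is thin for each $a \in \Pi$. The conjugates of a
thin set by a gentle set form a thin set, as one sees by conjugating a
segment one edge at a time. So products of gentle sets are gentle. Finite
sets are gentle. Each group $\langle T_\gamma\rangle$ is gentle too:
either it is a thin subgroup of $\Pi$, or we can use
$T_\gamma^naT_\gamma^{-n} = T_\gamma^nT_{a\gamma}^{-n}a$.

We claim that $\{g \in \Pi : \|g\| \leq R\}$ is thin. The group $G$ acts
cocompactly on $X$, with vertex stabilizers generated by two twists. So
such a $g$ is a product $g_1 \cdots g_k$, with $k$ bounded in terms of
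$R$. Each factor lies in a fixed finite set or in one of finitely many
fixed twist groups. Write $g_i = a_ih_i$, with $a_i$ in a fixed thin set
and $h_i$ in a fixed gentle subset of $G_\alpha$. For $g_i = T_\gamma^n$
we take $h_i = 1$ if $T_\gamma \in \Pi$. Otherwise we take
$h_i = T_{\gamma'}^n$, where $\gamma' \subset Y_\alpha$ has the same image
as $\gamma$. Put $u_i = h_1 \cdots h_i$. Then
\[
g = a_1\,(u_1a_2u_1^{-1}) \cdots (u_{k-1}a_ku_{k-1}^{-1})\,u_k ,
\]
and $u_k \in \Pi \cap G_\alpha = \langle T_\alpha\rangle$. This proves the
claim.

Measure distances in the Cayley tree by $\|g^{-1}h\|$. By the claim, for
each $R$ there is $R'$ such that a segment with endpoints within $R$ has
diameter at most $R'$. Root the tree at $1$, and cut it into blocks as
follows. The block of a root $v$ consists of the descendants $g$ for which
all of $[v,g]$ is within $R'$ of $v$. The children just outside the block
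are roots of the next generation.

Group together the blocks that have the same parent block, and color each
group by the parity of its generation. The groups are uniformly bounded. A
segment between distinct groups of one color contains the root of some
block and the root of one of its child blocks. These are more than $R'$
apart, so the endpoints of the segment are more than $R$ apart.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AB} P.~Abramenko and K.~Brown, \emph{Buildings}, Springer, 2008.

\bibitem{APW} J.~Aramayona, H.~Parlier and R.~Webb, Hyperbolic spaces not
quasi-isometric to curve complexes, arXiv:2507.08086.

\bibitem{BD} G.~Bell and A.~Dranishnikov, A Hurewicz-type theorem for
asymptotic dimension and applications to geometric group theory,
\emph{Trans. Amer. Math. Soc.} 358 (2006).

\bibitem{BF} G.~Bell and K.~Fujiwara, The asymptotic dimension of a curve
graph is finite, \emph{J. Lond. Math. Soc.} 77 (2008).

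\bibitem{Bestvina} M.~Bestvina, Characterizing $k$-dimensional universal
Menger compacta, \emph{Mem. Amer. Math. Soc.} 71 (1988).

\bibitem{BB} M.~Bestvina and K.~Bromberg, On the asymptotic dimension of
the curve complex, \emph{Geom. Topol.} 23 (2019).

\bibitem{BM} M.~Bestvina and G.~Mess, The boundary of negatively curved
groups, \emph{J. Amer. Math. Soc.} 4 (1991).

\bibitem{Bonk} M.~Bonk, Quasiconformal geometry of fractals, \emph{Proc.
ICM}, Madrid, 2006.

\bibitem{BS} M.~Bonk and O.~Schramm, Embeddings of Gromov hyperbolic
spaces, \emph{Geom. Funct. Anal.} 10 (2000).

\bibitem{BP} M.~Bourdon and H.~Pajot, Rigidity of quasi-isometries for
some hyperbolic buildings, \emph{Comment. Math. Helv.} 75 (2000).

\bibitem{Bowditch} B.~Bowditch, Large-scale rank and rigidity of the
Weil--Petersson metric, \emph{Groups Geom. Dyn.} 14 (2020).

\bibitem{Brock} J.~Brock, The Weil--Petersson metric and volumes of
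3-dimensional hyperbolic convex cores, \emph{J. Amer. Math. Soc.} 16
(2003).

\bibitem{BrockFarb} J.~Brock and B.~Farb, Curvature and rank of
Teichm\"uller space, \emph{Amer. J. Math.} 128 (2006).

\bibitem{CH} P.-E.~Caprace and F.~Haglund, On geometric flats in the
CAT(0) realization of Coxeter groups and Tits buildings, \emph{Canad. J.
Math.} 61 (2009).

\bibitem{ChH} J.~Chaika and S.~Hensel, Path-connectivity of the set of
uniquely ergodic and cobounded foliations, preprint, 2019.

\bibitem{DaSe} G.~David and S.~Semmes, \emph{Fractured fractals and broken
dreams}, Oxford University Press, 1997.

\bibitem{DT} S.~Dowdall and S.~Taylor, The co-surface graph and the
geometry of hyperbolic free group extensions, \emph{J. Topol.} 10 (2017).

\bibitem{DrSm} A.~Dranishnikov and J.~Smith, On asymptotic
Assouad--Nagata dimension, \emph{Topology Appl.} 154 (2007).

\bibitem{DS} J.~Dymara and T.~Schick, Buildings have finite asymptotic
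dimension, \emph{Russ. J. Math. Phys.} 16 (2009).

\bibitem{Gabai} D.~Gabai, Almost filling laminations and the connectivity
of ending lamination space, \emph{Geom. Topol.} 13 (2009).

\bibitem{Hakobyan} H.~Hakobyan, Quasisymmetrically co-Hopfian Sierpi\'nski
spaces and Menger curve, arXiv:1712.00526.

\bibitem{HP} S.~Hensel and P.~Przytycki, The ending lamination space of
the five-punctured sphere is the N\"obeling curve, \emph{J. Lond. Math.
Soc.} 84 (2011).

\bibitem{KLT} K.~Kawamura, M.~Levin and E.~Tymchatyn, A characterization
of 1-dimensional N\"obeling spaces, \emph{Topology Proc.} 22 (1997).

\bibitem{KL} B.~Kleiner and B.~Leeb, Rigidity of quasi-isometries for
symmetric spaces and Euclidean buildings, \emph{Publ. Math. IH\'ES} 86
(1997).

\bibitem{KW} L.~Kramer and R.~Weiss, Coarse equivalences of Euclidean
buildings, \emph{Adv. Math.} 253 (2014).

\bibitem{Luo} F.~Luo, Automorphisms of the complex of curves,
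\emph{Topology} 39 (2000).

\bibitem{MM} H.~Masur and Y.~Minsky, Geometry of the complex of curves II,
\emph{Geom. Funct. Anal.} 10 (2000).

\bibitem{RS} K.~Rafi and S.~Schleimer, Curve complexes are rigid,
\emph{Duke Math. J.} 158 (2011).

\bibitem{TV} P.~Tukia and J.~V\"ais\"al\"a, Quasisymmetric embeddings of
metric spaces, \emph{Ann. Acad. Sci. Fenn.} 5 (1980).

\bibitem{Walsh} J.~Walsh, Monotone and open mappings on manifolds I,
\emph{Trans. Amer. Math. Soc.} 209 (1975).

\bibitem{Wright} A.~Wright, Spheres in the curve graph and linear
connectivity of the Gromov boundary, arXiv:2304.03004.

\bibitem{Xie} X.~Xie, Quasi-isometric rigidity of Fuchsian buildings,
\emph{Topology} 45 (2006).

\end{thebibliography}

\end{document}
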